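\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lead}{top}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
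\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\begin{document}

\title[The limit distribution of the spectrum]{The limit distribution of the spectrum of isolated hypersurface singularities: the general case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 2$ and let $f\in\C[X_1,\ldots,X_n]$ have an isolated singularity at the origin, with Milnor number $\mu$ and generic polar curve $\Gamma$. In 1983 K.~Saito asked for which sequences of singularities the spectral numbers become distributed like a sum of $n$ independent uniform random variables. We prove that this happens if and only if $\mu(\Gamma)/\mu\to n-1$. No homogeneity or non-degeneracy is assumed. For every $f$ the two distribution functions differ by at most $n-1-(\mu(\Gamma)-1)/\mu$. We also show that convergence on an arbitrarily short interval $(0,\rho)$ forces convergence everywhere. The proof compares the filtrations on the local cohomology module $H^1_{(t-f)}(\C[X,t])$ with the multiplier ideals of the Jacobian ideal of $f$.
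\end{abstract}

\maketitle

\section*{Introduction}

Let $n\geq 2$ and let $R$ be the localization of $\C[X_1,\ldots,X_n]$ at $\m=(X_1,\ldots,X_n)$. Let $f\in\m^2$ be a polynomial with an isolated critical point at the origin. By finite determinacy, every isolated hypersurface singularity has such an equation. Set $J=(\partial_1f,\ldots,\partial_nf)$ and $\mu=\mu(f)=\ell(R/J)$. The analytic de Rham cohomology of the local cohomology module $B_f=H^1_{(t-f)}(R[t])$ with respect to $\partial_1,\ldots,\partial_n$ is the Gauss--Manin system of $f$. The pole order filtration and the Euler operator $\partial_tt$ attach to it rational numbers
\[
0<\alpha_1\leq\cdots\leq\alpha_\mu<n,\qquad \alpha_j+\alpha_{\mu+1-j}=n.
\]
They form the \emph{spectrum} of $f$. The spectrum records the Hodge filtration and the monodromy eigenvalues of the Milnor fibre; see \cite{St}.

Suppose for a moment that $f$ is homogeneous for weights $\deg X_i=\omega_i$, and let $\omega=\sum\omega_i$. Then $\alpha$ occurs $\dim(R/J)_{\alpha\deg f-\omega}$ times in the spectrum. For integral $\alpha$ these are the dimensions of the Koszul cohomology groups with which Puthenpurakal \cite[Theorem 2]{P} bounds the pole order filtration on the de Rham cohomology of $H^1_{(f)}(\C[X])$. Without a grading there is no such formula. We show that the Jacobian ideal still governs the distribution of the spectrum. Set
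\[
S_f(r)=\frac{\#\{j\mid\alpha_j\leq r\}}{\mu},\qquad
N(r)=\vol\{x\in[0,1]^n\mid x_1+\cdots+x_n\leq r\}.
\]

K.~Saito \cite[(2.5)]{KS} posed the problem of finding the sequences of singularities for which $S_f\to N$. He proved convergence for weighted homogeneous polynomials whose weights $\omega_i/\deg f$ tend to zero, and for certain sequences of irreducible plane curves. Almir\'on and Schulze \cite{AS} proved it for Newton non-degenerate singularities whose diagrams are growing multiples of one fixed diagram. They remark that it is unclear which limit one should take in general. For irreducible plane curves the convergent sequences were characterized in \cite{AAG}. We solve the problem for all isolated hypersurface singularities.

Let $\Gamma=\Gamma_f$ be the generic polar curve of $f$, i.e., the curve germ defined by $n-1$ general $\C$-linear combinations of the $\partial_if$. Let $\mu(\Gamma)$ be its Milnor number. We call
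\[
\eps(f)=n-1-\frac{\mu(\Gamma)-1}{\mu(f)}
\]
the \emph{polar defect} of $f$. We will see that $0<\eps(f)\leq n$. It bounds the error in Saito's approximation for each individual singularity.

\begin{thm}\label{thm1}
For every real number $r$,
\[
\sum_{k\in\Z}\bigl|S_f(r+k)-N(r+k)\bigr|\ \leq\ \eps(f).
\]
In particular $\sup|S_f-N|\leq\eps(f)$ and $\int_\RR|S_f-N|\leq\eps(f)$.
\end{thm}

Taking $r=0$ shows that the Hodge numbers of the Milnor fibre, divided by $\mu$, agree with the Eulerian numbers, divided by $n!$, up to a total error of $2\eps(f)$. For the geometric genus $p_g=\mu S_f(1)$ and the spectral genus $\widetilde p_g=\mu\int_0^1S_f$ of \cite{EF} we get
\[
\Bigl|\frac{p_g}{\mu}-\frac1{n!}\Bigr|\leq\eps(f),\qquad
\Bigl|\frac{\widetilde p_g}{\mu}-\frac1{(n+1)!}\Bigr|\leq\eps(f).
\]

The polar defect is also the only obstruction to convergence. Let $J_2=J_2(f)$ be the ideal generated by the first and second partial derivatives of $f$. Write $e(-)$ for the Hilbert--Samuel multiplicity, with $e(R)=0$.

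\begin{thm}\label{thm2}
Fix $n\geq2$ and let $f_1,f_2,\ldots$ be a sequence of isolated singularities in $n$ variables. The following conditions are equivalent.
\begin{enumerate}[\rm (1)]
\item $S_{f_l}(r)\to N(r)$ for every real $r$.
\item There is $\rho>0$ such that $\liminf_l S_{f_l}(r)\geq r^n/n!$ for all $0<r<\rho$.
\item $\mu(\Gamma_{f_l})/\mu(f_l)\to n-1$.
\item $e(J_2(f_l))/\mu(f_l)\to1$.
\end{enumerate}
Moreover there is a constant $c_n>0$, depending only on $n$, such that for every $f$
\[
c_n\,\eps(f)^{n+2}\ \leq\ \int_\RR|S_f-N|\ \leq\ \eps(f).
\]
\end{thm}

Conditions (3) and (4) involve no Hodge theory. Condition (2) involves only the multiplier ideals of $f$ with small exponent, yet it determines the limit of the whole spectrum. We do not claim that the exponent $n+2$ is optimal. Saito's separate question about the sign of $N-S_f$, for which see \cite{AS,EF2}, is not treated here.

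The next example shows how the criterion is used.

\begin{example}\label{ex}
Let $\fa$ be an $\m$-primary ideal and let $k\geq2$.
\begin{enumerate}[\rm (1)]
\item If $f$ lies in the integral closure $\ov{\fa^k}$, then $\eps(f)\leq n\bigl(1-(k-2)^ne(\fa)/\mu\bigr)$. So $S_{f_l}\to N$ whenever the multiplicities $\nu_l$ tend to infinity and $\mu(f_l)/\nu_l^n\to1$.
\item We have $\eps(f)\leq 2n^2/k$, independently of $\fa$, in each of the following cases.
\begin{enumerate}[\rm (a)]
\item $f$ is a general linear combination of polynomial generators of $\fa^k$.
\item $\fa$ is monomial, and $f$ is Newton non-degenerate with the same Newton polyhedron as $\fa^k$.
\end{enumerate}
\item If $f=X_1^k+\cdots+X_n^k$, then $\eps(f)=n/(k-1)$ and $\sup|S_f-N|\geq1/(2nk)$.
\item There are sequences with $\nu_l\to\infty$ for which $S_{f_l}$ does not converge to $N$.
\end{enumerate}
\end{example}

Case (2b) gives the theorem of \cite{AS} with a rate that is uniform in the Newton diagram. Part (3) shows that Theorem \ref{thm1} is sharp up to a factor depending on $n$.

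The paper has six sections. Section one states the known results that we use. Section two expresses the polar defect in terms of a resolution of $J$. Theorem \ref{thm1} is proved in section three. Section four explains the plan for Theorem \ref{thm2}, and section five carries it out. Section six verifies Example \ref{ex}.

\section{Preliminaries}

Throughout, $\{x\}=x-\lfloor x\rfloor$ and $x_+=\max\{x,0\}$. For $c\in\NN^n$ we write $|c|=\sum c_j$ and $(\partial f)^c=\prod(\partial_jf)^{c_j}$. We set $dX=dX_1\wedge\cdots\wedge dX_n$.

\begin{para}\label{res}
\emph{A resolution.} Let $U\subseteq\C^n$ be an affine open neighbourhood of the origin containing no other critical point of $f$. Fix a log resolution $\pi\colon Y\to U$ of $f$ and $J$ which is a composition of blow-ups with centres over the origin. Let $E_i$ be the components of the divisor $\pi^{-1}(0)$, and let $v_i=\ord_{E_i}$. Set
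\[
a_i=1+\ord_{E_i}(\pi^*dX),\qquad b_i=v_i(J),\qquad m_i=v_i(f).
\]
Note that $a_i\geq2$ and $b_i,m_i\geq1$. We put $K=\sum(a_i-1)E_i$ and $P=\sum b_iE_i$. Thus $\omega_Y\cong\cO_Y(K)$ and $J\cO_Y=\cO_Y(-P)$.
\end{para}

\begin{para}\label{mult}
\emph{Multiplier ideals.} Our reference is \cite[Chapter 9]{L}. An element $u$ lies in $\cJ(\fa^s)$ if and only if $v(u)+a(v)>s\,v(\fa)$ for every divisorial valuation $v$ over $R$, where $a(v)$ is the log discrepancy. It is enough to test the divisors of one log resolution. So
\begin{align*}
\cJ(J^s)&=\{u\in R\mid v_i(u)+a_i>sb_i\text{ for all }i\} &&(s\geq0),\\
\cJ(f^r)&=\{u\in R\mid v_i(u)+a_i>rm_i\text{ for all }i\} &&(0\leq r<1).
\end{align*}
We use the first formula for all real $s$. Then $J\cdot\cJ(J^s)\subseteq\cJ(J^{s+1})$. Two theorems are needed.

(a) \emph{Local vanishing} \cite[9.4.A]{L}. We have $R^q\pi_*\cO_Y(K-\lfloor sP\rfloor)=0$ for $q>0$ and $s\geq0$.

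(b) \emph{Restriction} \cite[9.5.A]{L}. Let $H=\{X_1=0\}$ and let $g\in R$ with $g|_H\neq0$. For rational $s>0$ and $0\leq s'<1$, every element of $\cJ\bigl(H,(g|_H)^s\bigr)$ is the restriction of an element of $\cJ(X_1^{s'}g^s)$.
\end{para}

\begin{para}\label{test}
\emph{Test ideals.} Fix a rational number $r>0$. After reduction to a general closed fibre of a model over a finitely generated $\Z$-algebra, $\cJ(J^r)$ becomes the test ideal $\tau(J^r)$; see \cite[Theorem 6.8]{HY}. In an $F$-finite regular ring of characteristic $p$ one has $\fa^{\lceil rq\rceil}\subseteq\tau(\fa^r)^{[q]}$ for every power $q$ of $p$; see \cite[Section 2]{BMS}.
\end{para}

\begin{para}\label{V}
\emph{The $V$-filtration.} Let $\varphi$ be a non-zero function on a smooth variety $Z$. The local cohomology module along the graph of $\varphi$ is
\[
B_\varphi=\bigoplus_{j\geq0}\cO_Z\,\partial_t^j\delta ,
\]
where $\delta$ is the class of $1/(t-\varphi)$. A vector field $\xi$ on $Z$ acts by
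\[
\xi(g\,\partial_t^j\delta)=\xi(g)\,\partial_t^j\delta-\xi(\varphi)g\,\partial_t^{j+1}\delta .
\]
Let $F_kB_\varphi$ be the sum of the terms with $j\leq k$. For $u\in F_kB_\varphi$ let $\lead_k(u)$ be the coefficient of $\partial_t^k\delta$. Let $V^\beta B_\varphi$ be the Kashiwara--Malgrange filtration, indexed so that $\partial_tt-\beta$ is nilpotent on $\mathrm{Gr}_V^\beta$. We write $F_kV^\beta=F_k\cap V^\beta$.

For $k\in\NN$ and rational $0<\beta\leq1$ set
\[
\tV^{k+\beta}=\lead_k(F_kV^\beta B_f)\subseteq R.
\]
These ideals form the decreasing \emph{microlocal $V$-filtration} of $R$; see \cite{S2}. Put $\tV^{>r}=\bigcup_{\alpha>r}\tV^\alpha$. We use three facts.

(a) For $r\geq0$ we have $\mu S_f(r)=\ell\bigl(R/(\tV^{>r}+J)\bigr)$; see \cite[Section 1]{JKSY}.

(b) For $0\leq r<1$ we have $\mu S_f(r)=\ell\bigl(R/\cJ(f^r)\bigr)$; see \cite{Bu,BS}.

(c) If $\varphi=y_1^m$ in local analytic coordinates and $\beta>0$, then $V^\beta B_\varphi$ is generated over $\cD_Z$ by $y_1^{\lceil\beta m\rceil-1}\delta$; see \cite[Section 2]{BS}.
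\end{para}

\begin{para}\label{direct}
\emph{Direct images.} Let $M=\omega_Y\otimes B_{f\circ\pi}$ be the right module associated with $B_{f\circ\pi}$. The direct image of $V^\beta M$ is computed by the relative Spencer complex
\[
C^{-q}=V^\beta M\otimes_{\cO_Y}\textstyle\bigwedge^qT_Y\otimes_{\cO_Y}\pi^*\cD_U,\qquad 0\leq q\leq n.
\]
It is filtered by
\[
F_kC^{-q}=\sum_{i+j+q=k}F_iV^\beta M\otimes\textstyle\bigwedge^qT_Y\otimes\pi^*F_j\cD_U,
\]
where $F_j\cD_U$ is the order filtration.

By M.~Saito's theorems \cite[3.3.17 and 5.3.1]{S1}, the direct image of $(M;F,V)$ is bistrict and induces the Kashiwara--Malgrange filtration on cohomology. Moreover $\omega_U\otimes B_f$ is a filtered direct summand of its zeroth cohomology. Hence there is a \emph{surjection}
\[
\mathrm{Tr}\colon R^0\pi_*(F_kC^\bullet)\longrightarrow\omega_U\otimes F_kV^\beta B_f .
\]
Over $U\setminus\{0\}$, where $\pi$ is an isomorphism, it is induced by the action map $u\otimes Q\mapsto uQ$. The case $k=0$ is the one used in \cite[Section 3]{BS}.
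\end{para}

We close with three identities for $N$.

\begin{lemma}\label{N}
\begin{enumerate}[\rm (1)]
\item $N(r)+N(n-r)=1$.
\item $\sum_{c\in\NN^n}N(s-|c|)=s^n/n!$ for $s\geq0$. In particular $N(r)=r^n/n!$ on $[0,1]$.
\item $\sum_{k\geq0}\bigl(1-N(r+k)\bigr)=(n+1)/2-r$ for $0\leq r<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) replace each $x_j$ by $1-x_j$. For (2) cut the simplex $\{x\geq0,\ \sum x_j\leq s\}$ along the unit cubes $c+[0,1]^n$. The sum in (3) is the integral of $\lceil x_1+\cdots+x_n-r\rceil$ over $[0,1]^n$. Since $\int_0^1\lceil x+y\rceil\,dx=y+1$, it equals $(n-1)/2-r+1$.
\end{proof}

\section{The polar defect}

The partial derivatives of $f$ define a morphism $\gamma\colon Y\to\PP^{n-1}$ with $\gamma^*\cO(1)=\cO_Y(-P)$. Let
\[
d_i=\bigl((-P)^{n-1}\cdot E_i\bigr)\geq0
\]
be the degree of $\gamma|_{E_i}$. The next result exhibits $\eps(f)$ as a weighted average of the ratios $a_i/b_i$.

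\begin{proposition}\label{formula}
We have $\mu=\sum d_ib_i$ and $\mu\,\eps(f)=\sum d_ia_i$. If $h$ is the Hessian determinant of $f$, then $\sum d_iv_i(h)=(n-\eps(f))\mu$.
\end{proposition}
\begin{proof}
Let $g_1,\ldots,g_n$ be general linear combinations of the $\partial_jf$, so that $\Gamma$ is defined by $g_1,\ldots,g_{n-1}$. Let $\widetilde\Gamma$ be the corresponding general fibre of $\gamma$. It is a smooth curve with no component in $\pi^{-1}(0)$, and $\widetilde\Gamma\cdot E_i=d_i$. So the complete intersection $\Gamma$ is reduced, and $\widetilde\Gamma$ is its normalization.

Fix a non-zero $g\in R$. The strict transform of its divisor meets $\pi^{-1}(0)$ in dimension at most $n-2$, and a general fibre of $\gamma$ avoids this set. Hence
\begin{equation}\label{degree}
\ell\bigl(\cO_\Gamma/(g)\bigr)=\sum d_iv_i(g).
\end{equation}
On $\widetilde\Gamma$ the function $g_n$ generates $\cO(-P)$. Therefore $\mu=\ell(\cO_\Gamma/(g_n))=\sum d_ib_i$.

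The Jacobian determinant of $g_1,\ldots,g_n$ is a non-zero scalar multiple of $h$. The L\^e--Greuel formula \cite[(5.11)]{Lo}, applied to $g_n$ on $\Gamma$, reads
\[
\ell\bigl(\cO_\Gamma/(h)\bigr)=\mu(\Gamma)+\mu-1=(n-\eps(f))\mu .
\]
With \eqref{degree} this gives the last assertion.

Suppose $d_i>0$. At a general point of $E_i$ we have $v_i(g_1)=b_i$, and the functions $z_j=g_j/g_1$, $j\geq2$, restrict to local coordinates on $E_i$. So the form
\[
dg_1\wedge\cdots\wedge dg_n=g_1^{n-1}\,dg_1\wedge dz_2\wedge\cdots\wedge dz_n
\]
has order exactly $nb_i-1$ along $E_i$. It is a scalar multiple of $\pi^*(h\,dX)$, so $v_i(h)=nb_i-a_i$. Multiplying by $d_i$ and summing gives $(n-\eps(f))\mu=n\mu-\sum d_ia_i$.
\end{proof}

\begin{remark}\label{rem}
It follows that $2/\mu\leq\eps(f)\leq n$. Since $n-1-\mu(\Gamma)/\mu=\eps(f)-1/\mu$, we obtain
\[
\frac{\eps(f)}2\ \leq\ n-1-\frac{\mu(\Gamma)}{\mu}\ \leq\ \eps(f).
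\]
\end{remark}

\begin{lemma}\label{drop}
For all $g\in R$ and all $i,j$ we have $v_i(\partial_jg)\geq v_i(g)-a_i$. Furthermore $b_i+1\leq m_i\leq b_i+a_i$.
\end{lemma}
\begin{proof}
Up to sign, $\partial_jg\,dX$ is the wedge product of $dg$ with the $dX_l$, $l\neq j$. So its pull-back has order at least $v_i(g)-1$ along $E_i$. This order equals $v_i(\partial_jg)+a_i-1$, which proves the first claim. Taking $g=f$ gives $m_i\leq b_i+a_i$.

The form $d(f\circ\pi)$ has order exactly $m_i-1$ along $E_i$. By the chain rule its coefficients lie in $J\cO_Y$. Thus $m_i-1\geq b_i$.
\end{proof}

\begin{proposition}\label{second}
We have
\[
\frac{\eps(f)}{n}\ \leq\ 1-\frac{e(J_2)}{\mu}\ \leq\ n\,\eps(f).
\]
\end{proposition}
\begin{proof}
Set $e'=\sum d_iv_i(J_2)$. If $J_2\neq R$, then by \eqref{degree} this is the mixed multiplicity of $n-1$ copies of $J$ and one copy of $J_2$. We have
\[
e(J_2)\leq e'\qquad\text{and}\qquad (e')^n\leq\mu^{n-1}e(J_2).
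\]
The first inequality holds because $J\subseteq J_2$. The second is the Teissier--Rees--Sharp inequality \cite[Section 17.7]{SH}. Both are trivial if $J_2=R$.

Since $h\in J_2^n$, Proposition \ref{formula} gives $(n-\eps(f))\mu\geq ne'\geq n\,e(J_2)$. This is the left-hand inequality.

For the right-hand one we may assume $\eps(f)<1$. By Lemma \ref{drop} we have $v_i(J_2)\geq b_i-a_i$, so $e'\geq(1-\eps(f))\mu$. Hence $e(J_2)/\mu\geq(1-\eps(f))^n\geq1-n\eps(f)$.
\end{proof}

\begin{para}\label{theta}
The polar defect also appears in the Hilbert function of the multiplier ideals of $J$. Define
\[
\lambda(s)=\ell\bigl(R/\cJ(J^s)\bigr),\qquad
\theta(r)=\frac1\mu\sum_id_i\Bigl(\frac{a_i-1}{2}+\{rb_i\}\Bigr).
\]
The function $\theta$ has period $1$. We have $\int_0^1\{rb_i\}\,dr=1/2$. Also $\{(-r-\eta)b_i\}$ tends to $1-\{rb_i\}$ as $\eta\downarrow0$. So Proposition \ref{formula} yields
\begin{equation}\label{thetaid}
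\int_0^1\theta(r)\,dr=\frac{\eps(f)}2,\qquad
\theta(r)+\lim_{\eta\downarrow0}\theta(-r-\eta)=\eps(f).
\end{equation}
\end{para}

\begin{proposition}\label{hilbert}
Fix $0\leq r<1$. On the whole set $r+\NN$, the function $\lambda(s)/\mu$ agrees with a polynomial of the form
\[
\frac{s^n}{n!}-\theta(r)\frac{s^{n-1}}{(n-1)!}+\text{terms of degree at most } n-2 .
\]
\end{proposition}
\begin{proof}
Let $\ov Y\supset Y$ be obtained from $\PP^n$ by the blow-ups that make up $\pi$. For $s\in r+\NN$ put $D=\lfloor sP\rfloor$. Then $D=sP-B$, where $B=\sum\{rb_i\}E_i$ does not depend on $s$. Local vanishing, applied with exponents $0$ and $s$, gives
\[
\lambda(s)=\chi(\omega_{\ov Y}|_D)=\chi(\omega_{\ov Y})-\chi\bigl(\omega_{\ov Y}(-D)\bigr).
\]
By Riemann--Roch the right side is a polynomial in $D$. Its terms of degree $n$ and $n-1$ are
\[
-\frac{(-D)^n}{n!}-\frac{K\cdot(-D)^{n-1}}{2\,(n-1)!}.
\]
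Substitute $D=sP-B$. The coefficient of $s^n/n!$ is $(-P)^{n-1}\cdot P=\mu$. The coefficient of $s^{n-1}/(n-1)!$ is $-(-P)^{n-1}\cdot(B+K/2)=-\mu\,\theta(r)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We compare both $S_f$ and $N$ with a third distribution function, which depends only on the ideal $J$:
\[
G(r)=\frac1\mu\,\ell\bigl(R/(\cJ(J^r)+J)\bigr).
\]
It is a non-decreasing, right continuous step function. It vanishes for $r\leq0$ and equals $1$ for large $r$. Hodge theory will give $G\leq S_f$, and the Frobenius map will give $G\leq N$. The Hilbert polynomial will then show that $G$ is close to $N$.

The proof of the first inequality is modelled on the birational transformation rules for Hodge ideals \cite{MP} and for higher multiplier ideals \cite{SY}.

\begin{proposition}\label{hodge}
For $r\geq0$ we have $\tV^{>r}\subseteq\cJ(J^r)$. Consequently $G\leq S_f$.
\end{proposition}
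\begin{proof}
Fix $k\in\NN$ and a rational number $0<\beta\leq1$. We claim that
\begin{equation}\label{val}
v_i(g)+a_i\ \geq\ \beta m_i+kb_i\qquad\text{for all }g\in\tV^{k+\beta}\text{ and all }i.
\end{equation}
If $k+\beta>r$, the right side exceeds $rb_i$ by Lemma \ref{drop}. So \eqref{val} implies the inclusion, and then \ref{V}(a) gives $G\leq S_f$.

We use the notation of \ref{direct}. Since $\pi^*\cD_U$ is free over $\cO_Y$ on the monomials $\partial^c$, we have
\[
F_kC^0=\bigoplus_{|c|\leq k}F_{k-|c|}V^\beta M\otimes\partial^c .
\]
Define
\[
\sigma\colon F_kC^0\to\omega_Y,\qquad \sigma(u\otimes\partial^c)=\lead_{k-|c|}(u)\cdot\pi^*(\partial f)^c ,
\]
and let $\cL\subseteq\omega_Y$ be its image.

On the right module $\omega_U\otimes B_f$, the operator $\partial_j$ raises the filtration $F$ by one and multiplies the top coefficient by $\partial_jf$. Thus, away from $\pi^{-1}(0)$, the map $\sigma$ is the action map followed by $\lead_k$. In particular it kills the image of $F_kC^{-1}$ there. As $\omega_Y$ is torsion free, it kills that image everywhere. So $\sigma$ is a map of complexes $F_kC^\bullet\to\cL$, and it induces
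\[
R^0\pi_*(F_kC^\bullet)\longrightarrow\pi_*\cL\subseteq\pi_*\omega_Y=\omega_U .
\]
This map agrees with $\lead_k\circ\,\mathrm{Tr}$ away from the origin, hence everywhere. Since $\mathrm{Tr}$ is surjective, $\pi^*(g\,dX)$ is a section of $\cL$ near $\pi^{-1}(0)$ for every $g\in\tV^{k+\beta}$.

It remains to bound the order of $\cL$ along $E_i$. At a general point of $E_i$ choose coordinates with $f\circ\pi=y_1^{m_i}$. The generator $u_0=y_1^{\lceil\beta m_i\rceil-1}\delta$ of \ref{V}(c) is killed by $\partial/\partial y_l$ for $l\geq2$. So every section of $V^\beta B_{f\circ\pi}$ is an $\cO_Y$-linear combination of the elements $(\partial/\partial y_1)^ju_0$. The $j$-th of these has degree exactly $j$ in $\partial_t$, and its top coefficient has order $\lceil\beta m_i\rceil-1+j(m_i-1)$. The degrees being distinct, a section of $F_jV^\beta$ involves only the elements with index at most $j$. Hence the order of $\cL$ along $E_i$ is at least
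\[
\min_{0\leq j\leq k}\bigl(\lceil\beta m_i\rceil-1+j(m_i-1)+(k-j)b_i\bigr)\ \geq\ \beta m_i-1+kb_i .
\]
Here we used $m_i-1\geq b_i$. The order of $\pi^*(g\,dX)$ is $v_i(g)+a_i-1$, so \eqref{val} follows.
\end{proof}

The function $N$ enters through the comparison of ordinary and Frobenius powers of a parameter ideal. This device is familiar from Hilbert--Kunz theory; see \cite{WY}.

\begin{proposition}\label{frob}
We have $G\leq N$.
\end{proposition}
\begin{proof}
By right continuity it suffices to treat a rational number $r>0$. Reduce to a general closed fibre, of characteristic $p$, as in \ref{test}. Denote the reductions of $R$ and $J$ by $R'$ and $J'$, and let $\tau=\tau(J'^{\,r})$. By generic freeness we may assume that $\ell(R'/J')=\mu$ and $\ell(R'/(\tau+J'))=\mu G(r)$.

Let $q$ be a power of $p$. The ring $R'$ is regular of dimension $n$, and $J'^{\,\lceil rq\rceil}\subseteq\tau^{[q]}$. Therefore
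\[
q^n\mu\,G(r)=\ell\bigl(R'/(\tau^{[q]}+J'^{[q]})\bigr)\leq\ell\bigl(R'/(J'^{\,\lceil rq\rceil}+J'^{[q]})\bigr).
\]
Filter the last ring by the powers of $J'$. The associated graded module is generated over $R'/J'$ by the $(\partial f)^c$ with $|c|<rq$ and all $c_j<q$. So
\[
G(r)\leq q^{-n}\,\#\bigl\{c\in\{0,\ldots,q-1\}^n\ \big|\ |c|<rq\bigr\}.
\]
The right side tends to $N(r)$ as $q\to\infty$.
\end{proof}

\begin{proposition}\label{gap}
\begin{enumerate}[\rm (1)]
\item $\lambda(s)\leq\mu\,s^n/n!$ for all $s\geq0$.
\item $\sum_{k\in\Z}\bigl(N(r+k)-G(r+k)\bigr)\leq\theta(r)$ for all real $r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $0<\gamma_1\leq\cdots\leq\gamma_\mu$ be the jumps of $\mu G$, counted with multiplicity. Choose a basis of $R/J$ adapted to the images of the ideals $\cJ(J^s)$. It lifts to elements $u_1,\ldots,u_\mu$ with $u_j\in\cJ(J^s)$ for all $s<\gamma_j$.

The products $(\partial f)^cu_j$ span $R$ over $\C$ modulo any power of $J$. So they span $R/\cJ(J^s)$. Such a product lies in $\cJ(J^s)$ when $s<\gamma_j+|c|$. Hence
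\begin{equation}\label{span}
\lambda(s)\ \leq\ \sum_{j=1}^{\mu}\#\{c\in\NN^n\mid|c|\leq s-\gamma_j\}\ =\ \mu\sum_{c\in\NN^n}G(s-|c|).
\end{equation}
Now (1) follows from Proposition \ref{frob} and Lemma \ref{N}(2).

In (2) both sides have period $1$, so let $0\leq r<1$. Put $k_j=\lceil\gamma_j-r\rceil$. This is the number of integers $k\geq0$ with $r+k<\gamma_j$. So the mean of the $k_j$ is
\[
\ov k=\sum_{k\geq0}\bigl(1-G(r+k)\bigr).
\]
For $s=r+k$ with $k$ a large integer, the middle term of \eqref{span} is
\[
\sum_{j=1}^\mu\binom{k-k_j+n}{n}
=\mu\,\frac{k^n}{n!}+\mu\Bigl(\frac{n+1}2-\ov k\Bigr)\frac{k^{n-1}}{(n-1)!}+O(k^{n-2}).
\]
On the other hand, Proposition \ref{hilbert} gives
\[
\lambda(r+k)=\mu\,\frac{k^n}{n!}+\mu\bigl(r-\theta(r)\bigr)\frac{k^{n-1}}{(n-1)!}+O(k^{n-2}).
\]
The leading terms agree, so \eqref{span} forces $\ov k-\bigl((n+1)/2-r\bigr)\leq\theta(r)$. By Lemma \ref{N}(3) the left side is $\sum_{k\geq0}(N-G)(r+k)$. The terms with $k<0$ vanish.
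\end{proof}

The symmetry of the spectrum turns these one-sided estimates into a two-sided one.

\begin{proof}[Proof of Theorem \ref{thm1}]
By Propositions \ref{hodge} and \ref{frob} we have $(N-S_f)_+\leq N-G$. So Proposition \ref{gap}(2) gives, for all real $r$,
\begin{equation}\label{half}
\sum_{k\in\Z}(N-S_f)_+(r+k)\leq\theta(r).
\end{equation}
The spectrum is invariant under $\alpha\mapsto n-\alpha$. Together with Lemma \ref{N}(1), this shows that
\[
(S_f-N)(x)=\lim_{\eta\downarrow0}\,(N-S_f)(n-x-\eta).
\]
All our sums have boundedly many non-zero terms. Applying \eqref{half} to $-r-\eta$ and letting $\eta\downarrow0$, we get
\[
\sum_{k\in\Z}(S_f-N)_+(r+k)\leq\lim_{\eta\downarrow0}\theta(-r-\eta).
\]
Add this to \eqref{half} and use \eqref{thetaid}. This proves the main inequality, and with it the bound on the supremum. Integrating over $0\leq r<1$ gives the bound on the integral.
\end{proof}

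\section{Outline of proof of Theorem \ref{thm2}}

By Remark \ref{rem} and Proposition \ref{second}, each of (3) and (4) says that $\eps(f_l)\to0$. By Theorem \ref{thm1} this implies (1), and (1) implies (2). What remains is to recover $\eps(f)$ from the small spectral numbers.

\begin{para}
The first step is to reduce to a bounded range of exponents. Put
\[
\Delta(s)=\frac{s^n}{n!}-\frac{\lambda(s)}{\mu}\qquad(s\geq0).
\]
This is non-negative by Proposition \ref{gap}(1). Proposition \ref{hilbert} holds for every $s\geq0$, not only for large $s$. So $\theta$, and hence $\eps(f)$, is controlled by the values of $\Delta$ on $[0,n]$. We therefore need a lower bound for $\lambda$ on $[0,n]$.
\end{para}

\begin{para}
The second step is to pass from $f$ to $J$. Proposition \ref{hodge} bounds $\lambda$ from above by the spectrum, which is the wrong direction. However $m_i\leq b_i+a_i$, so for small $r$ the ideal $\cJ(f^r)$ contains a multiplier ideal of $J$ whose exponent is only slightly larger than $r$.
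\end{para}

\begin{para}
The third step is to change the scale from small exponents to exponents of size $n$. The restriction theorem allows us to extract an approximate $k$-th root of a function while keeping track of its initial monomial. This shows that multiplying the exponent by about $k$ multiplies the colength by at least $k^n$. The use of initial monomials to bound lengths by multiplier ideals is in the spirit of \cite{dFEM}. Proposition \ref{scale} performs the second and third steps together.
\end{para}

\section{Proof of Theorem \ref{thm2}}

\begin{para}\label{initial}
For non-zero $g\in R$ let $\ini(g)\in\NN^n$ be the lexicographically least exponent in the Taylor series of $g$. Thus its first entry $c_1$ is the order of $g$ along $X_1=0$, and the other entries are $\ini\bigl((g/X_1^{c_1})|_{X_1=0}\bigr)$. For an ideal $\fa$ let $\ini(\fa)=\{\ini(g)\mid0\neq g\in\fa\}$. If $\fa$ contains a power $\m^d$, then
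\[
\ell(R/\fa)=\#\bigl(\NN^n\setminus\ini(\fa)\bigr).
\]
Indeed $\ini(\fa)$ contains every $c$ with $|c|\geq d$. Its other elements are the pivots of the subsp $\fa/\m^d\subseteq R/\m^d$ in the monomial basis.
\end{para}

\begin{lemma}\label{root}
Let $g\in R$ be non-zero with $\ini(g)=(c_1,\ldots,c_n)$, and let $s>0$ be rational. Then there is $u\in\cJ(g^s)$ with $\ini(u)=(\lfloor sc_1\rfloor,\ldots,\lfloor sc_n\rfloor)$.
\end{lemma}
\begin{proof}
We use induction on the number of variables. In one variable $\cJ(g^s)$ is generated by $X_1^{\lfloor sc_1\rfloor}$.

In general write $g=X_1^{c_1}g'$ and let $H=\{X_1=0\}$. By induction, $\cJ\bigl(H,(g'|_H)^s\bigr)$ contains an element with initial exponent $(\lfloor sc_2\rfloor,\ldots,\lfloor sc_n\rfloor)$. By \ref{mult}(b) this element is the restriction of some $u'\in\cJ\bigl(X_1^{\{sc_1\}}g'^{\,s}\bigr)$. Take $u=X_1^{\lfloor sc_1\rfloor}u'$.
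\end{proof}

\begin{proposition}\label{scale}
For every real $s\geq0$ and every integer $k\geq1$,
\[
\lambda(s)\ \geq\ k^n\mu\,S_f\Bigl(\frac{s}{k+1+s}\Bigr).
\]
\end{proposition}
\begin{proof}
Put $r=s/(k+1+s)$, so that $0\leq r<1$. Let $g\in\cJ(J^s)$ be non-zero and let $u\in\cJ(g^{1/k})$. Using Lemma \ref{drop} we find, for every $i$,
\[
k\bigl(v_i(u)+a_i\bigr)\ >\ v_i(g)\ >\ sb_i-a_i\ \geq\ sm_i-(1+s)a_i .
\]
Since $v_i(u)\geq0$, it follows that $(k+1+s)(v_i(u)+a_i)>sm_i$. Thus
\[
\cJ(g^{1/k})\subseteq\cJ(f^r).
\]
By Lemma \ref{root}, the map $c\mapsto(\lfloor c_1/k\rfloor,\ldots,\lfloor c_n/k\rfloor)$ therefore sends $\ini(\cJ(J^s))$ into $\ini(\cJ(f^r))$. So each exponent outside $\ini(\cJ(f^r))$ has $k^n$ preimages, all outside $\ini(\cJ(J^s))$. By \ref{initial} we get $\lambda(s)\geq k^n\ell(R/\cJ(f^r))$. Now apply \ref{V}(b).
\end{proof}

\begin{proposition}\label{converse}
For every integer $L\geq n+2$,
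\[
\eps(f)\ \leq\ 2^{n-1}\left(\frac{n^{n+2}}{n!\,L}+L^{n+1}\int_0^{n/L}(N-S_f)_+\right).
\]
\end{proposition}
\begin{proof}
Let $0\leq r<1$. By Proposition \ref{hilbert}, the function $j\mapsto\Delta(r+j)$ on $\NN$ is a polynomial of degree at most $n-1$. Its coefficient of $j^{n-1}$ is $\theta(r)/(n-1)!$. Take the $(n-1)$-th difference and use $\Delta\geq0$ to get
\[
\theta(r)=\sum_{j=0}^{n-1}(-1)^{n-1-j}\binom{n-1}{j}\Delta(r+j)\ \leq\ 2^{n-2}\sum_{j=0}^{n-1}\Delta(r+j).
\]
Integrating over $r$ and using \eqref{thetaid}, we obtain
\begin{equation}\label{int}
\eps(f)\leq2^{n-1}\int_0^n\Delta(s)\,ds .
\end{equation}

Set $k=L-n-1\geq1$ and let $0\leq s\leq n$. Then $s/L\leq s/(k+1+s)$, so Proposition \ref{scale} gives $\lambda(s)\geq k^n\mu S_f(s/L)$. Also $N(s/L)=s^n/(n!\,L^n)$. Therefore
\begin{align*}
\Delta(s)&\leq\frac{s^n}{n!}\Bigl(1-\frac{k^n}{L^n}\Bigr)+k^n\,(N-S_f)(s/L)\\
&\leq\frac{s^n}{n!}\cdot\frac{n(n+1)}{L}+L^n\,(N-S_f)_+(s/L).
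\end{align*}
Substituting this in \eqref{int} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We saw in section four that (3) and (4) are each equivalent to $\eps(f_l)\to0$, that this implies (1), and that (1) implies (2).

Assume (2). Fix an integer $L\geq n+2$ with $n/L<\rho$. On $[0,n/L]$ the functions $(N-S_{f_l})_+$ are bounded by $1$ and tend to zero pointwise. So their integrals tend to zero, and Proposition \ref{converse} gives
\[
\limsup_l\eps(f_l)\leq\frac{2^{n-1}n^{n+2}}{n!\,L}.
\]
Letting $L\to\infty$ shows that $\eps(f_l)\to0$. Hence the four conditions are equivalent.

Now let $W=\int_\RR|S_f-N|$, so that $0<W\leq n$. Theorem \ref{thm1} gives $W\leq\eps(f)$. Apply Proposition \ref{converse} with $L=n+1+\lceil W^{-1/(n+2)}\rceil$. Since $W\leq n$, we have
\[
W^{-1/(n+2)}\leq L\leq C\,W^{-1/(n+2)}
\]
with $C$ depending only on $n$. So both terms in Proposition \ref{converse} are at most $C'W^{1/(n+2)}$, with $C'$ depending only on $n$. This proves $c_n\eps(f)^{n+2}\leq W$.
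\end{proof}

\section{Example \ref{ex}}

\begin{para}
The derivation $T^{-1}\partial_j$ preserves the extended Rees algebra $R[\fa T,T^{-1}]$. By Seidenberg's theorem \cite{Se}, a derivation of a Noetherian domain containing $\mathbb{Q}$ preserves its normalization. Here the normalization is $\bigoplus_l\ov{\fa^l}\,T^l$. Thus $\partial_j$ maps $\ov{\fa^l}$ into $\ov{\fa^{l-1}}$.

Let $f\in\ov{\fa^k}$. Then $J_2\subseteq\ov{\fa^{k-2}}$, so $e(J_2)\geq(k-2)^ne(\fa)$. Proposition \ref{second} now gives the inequality in (1). For the last statement of (1), take $\fa=\m$ and $k=\nu_l$.
\end{para}

\begin{para}
To prove (2) it suffices to show that $\mu\leq e(\fa^k)=k^ne(\fa)$. For then (1) gives
\[
\eps(f)\leq n\bigl(1-(1-2/k)^n\bigr)\leq 2n^2/k .
\]

In case (a), let $\psi\colon Z\to\C^n$ be a log resolution of $\fa^k$. By Bertini's theorem, at each point over the origin there are local analytic coordinates with the following properties. The ideal $\fa^k\cO_Z$ is generated by a monomial $y^c$ with $c\neq0$. The function $f\circ\psi$ is either $y^c$, or $y^cy_n$ with $c_n=0$. In both cases $y^c$ lies in the Jacobian ideal of $f\circ\psi$, which is contained in $J\cO_Z$. Hence $\fa^k\subseteq\ov J$. So the critical point of $f$ is isolated, and $\mu=e(J)\leq e(\fa^k)$.

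In case (b), Kouchnirenko \cite{Ko} shows that the colength of $(X_1\partial_1f,\ldots,X_n\partial_nf)$ is $n!$ times the volume under the Newton diagram. This number is $e(\fa^k)$. The ideal is contained in $J$, so again $\mu\leq e(\fa^k)$.
\end{para}

\begin{para}
Let $f=X_1^k+\cdots+X_n^k$. We may take $\pi$ to be the blow-up of the origin. There is one exceptional divisor, with $a_1=n$ and $b_1=k-1$. By Proposition \ref{formula}, $\eps(f)=n/(k-1)$.

The spectral numbers lie in $\frac1k\Z\cap(0,n)$, so $S_f$ has a jump of size at least $1/(nk)$. As $N$ is continuous, $\sup|S_f-N|\geq1/(2nk)$. This is (3).
\end{para}

\begin{para}
Fix $l\geq2$ and set $g=X_1^l+\cdots+X_n^l$. The first and second partial derivatives of $g^2$ vanish simultaneously only at the origin. So $J_2(g^2)$ is $\m$-primary.

For $d>2l$ let $f=g^2+g_d$, where $g_d$ is a general form of degree $d$. The argument of case (2a), applied to the ideal $(g^2)+\m^d$, shows that $f$ has an isolated critical point. Its multiplicity is $2l$. For large $d$, Nakayama's lemma gives $J_2(f)=J_2(g^2)$. On the other hand $J\subseteq(g)+\m^{d-1}$, so $\mu(f)\geq d-1$.

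Choose $d$ so large that $e(J_2(f))/\mu(f)\leq1/2$, and call the resulting polynomial $f_l$. Then $\nu_l\to\infty$, while condition (4) of Theorem \ref{thm2} fails. Hence $S_{f_l}$ does not converge to $N$. This is (4).
\end{para}

\end{document}
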